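\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\bf Decay of correlations implies uniqueness\\ of the Gibbs state in planar spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Edwards--Anderson spin glass on $\Z^2$, with $\pm J$, Gaussian or
more general symmetric couplings, at an arbitrary positive temperature. We prove that
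if the two point function with free boundary conditions is small enough in one
large box, then the Gibbs state is almost surely unique. Moreover, the influence of every
boundary condition, even one chosen with knowledge of the couplings, decays
exponentially.

The converse also holds. Exponential uniqueness is therefore characterized by a finite
volume condition, and it holds on an open set of temperatures. The same condition is
equivalent to clustering of truncated correlations, so a spin glass phase in the plane
would have to be massless.
\end{abstract}

\section{Introduction}

The Edwards--Anderson (EA) spin glass on $\Z^2$ is believed to have no phase transition
at positive temperature. This belief has two readings. In simulations it means that
the squared two point function, computed with free or periodic boundary conditions and averaged over the
couplings, decays exponentially \cite{KLY04}. In the mathematical literature it means
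that the Gibbs state is unique for almost every choice of the couplings.

The second reading involves all boundary conditions, including those tailored to the couplings, and for
spin glasses this makes a difference. There are long range models which are disordered under
boundary conditions independent of the couplings, and yet have many Gibbs states
\cite{FZ87,GNS93}. The two notions are known as weak and strong uniqueness. For Ising
ferromagnets they are related by monotonicity, but a spin glass has no extremal boundary condition.
The usual rigorous criteria \cite{BD87,N97} control all boundary conditions at once by a
percolation argument, and they apply only at high temperature. With the planar problem in mind,
Gandolfi \cite{G18} proposed a finer criterion based on two copies of the model. It asks that the
blue bonds of \cite{MNS08} do not percolate, again under every boundary condition.

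In this paper we show that in the plane the first reading implies the second, at every temperature.
It is enough that the free two point function be smaller than a stretched exponential in a
single large box. From this we obtain almost sure uniqueness of the Gibbs state, with an exponential
bound on the influence of the worst boundary condition. The finite volume condition is
also necessary for such a bound. To our knowledge, this is the first criterion
for a short range spin glass that involves only the free two point function and is both necessary
and sufficient for exponential uniqueness.

A union bound over boundary conditions cannot give this result. A box of radius $L$ has $2^{8L+4}$
of them, while the estimates available for a fixed one fail with probability at best
$e^{-cL}$, where $c$ is small at low temperature. We use instead the free fermion structure of
planar Ising models. It shows that a boundary condition reaches only a depth proportional to the
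free energy that can be gained by reversing one boundary arc. The main step is to prove that this
gain is $o(L)$ for all boundary conditions simultaneously. We do so by comparing a given boundary
condition with the best one obtainable from it by reversing $k$ arcs, for a bounded and
well chosen $k$.

We do not prove that the finite volume condition holds at all temperatures. The conjecture that the
critical temperature is zero remains open, and our result reduces it to a statement about the free two
point function.

Section 2 collects the tools, and Section 3 contains the main theorem and its proof. Section 4
draws some consequences and compares them with earlier work.

\section{Preliminaries}

\subsection{Boundary conditions and strings}

Let $|v|$ be the maximum norm on $\Z^2$. We write $\La_r(v)=\{u:|u-v|\le r\}$ for the box of radius $r$
centered at $v$, and we set $\La_r=\La_r(0)$ and $\partial\La_r=\{u:|u|=r\}$. An edge is an {\bf inner edge} of a
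box if both its endpoints lie in the box, and a {\bf spoke} if exactly one does. For $e=\{u,v\}$ we
put $\sigma_e=\sigma_u\sigma_v$.

The couplings $J_e$ are independent and identically distributed under $\PP$. Throughout, we assume that
\begin{equation}\label{law}
\text{the law of $J_e$ is symmetric,}\qquad \PP(J_e=0)=0,\qquad
\E\, e^{\kappa J_e^2}<\infty\ \text{ for some }\kappa>0 .
\end{equation}
This covers the $\pm J$ and the Gaussian models.

A boundary condition $\tau$ for a box $\La$ assigns a
spin to the outer endpoint of each spoke. The partition function is
\[
Z^\tau_\La(J)=\sum_{\sigma\in\{-1,1\}^\La}\exp\Big(\beta\sum_e J_e\sigma_e\Big),
\]
where $e$ runs over the inner edges and the spokes, and $\av{\cdot}^\tau_\La$ is the corresponding
Gibbs average. For free boundary conditions we drop the spokes and write $Z_\La(J)$ and
$\av{\cdot}_\La$. Constants $c,C$ depend on the law of the couplings and on an upper bound
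for $\beta$, unless other dependencies are indicated. An event depending on $L$ has {\bf overwhelming probability}
if it fails with probability $O(L^{-n})$ for every $n$.

Joining the outer endpoints of consecutive spokes of $\La$ by straight segments gives a cycle, which we call the
{\bf ring}. Let $\hat\La$ be the plane graph formed by the inner edges, the spokes and the ring.
For $\La=\La_r$ its bounded faces are indexed by the points of $(\Z+\frac12)^2$ of norm at most
$r+\frac12$. Those touching the ring are the boundary faces.

A {\bf string} is a dual path through
bounded faces, identified with the set of edges that it crosses an odd number of times. It never contains
an edge of the ring. A string is straight if it is horizontal or vertical, and any two bounded faces can be
joined by two straight strings. An {\bf arc} is a possibly empty set of cyclically consecutive spokes. It is a string
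joining two boundary faces.

For a set of edges $F$, let $J^F$ be obtained from $J$ by changing the signs of the couplings in $F$.
For deterministic $F$, the couplings $J^F$ have the same law as $J$. If $I$ is an arc and $\tau^I$ is $\tau$ reversed on $I$,
then $Z_\La^{\tau^I}(J)=Z_\La^\tau(J^I)$. Clearly
\begin{equation}\label{crude}
|\log Z^\tau_\La(J^F)-\log Z^\tau_\La(J)|\le 2\beta\sum_{e\in F}|J_e| .
\end{equation}
If two strings $\gamma,\gamma'$ have the same end faces, then $\gamma\triangle\gamma'$ is the edge
boundary of a subset of $\La$. Reversing the spins in that subset gives, for every $F$,
\begin{equation}\label{gauge}
Z^\tau_\La(J^{F\triangle\gamma})=Z^\tau_\La(J^{F\triangle\gamma'}).
\end{equation}

With free boundary conditions, \eqref{crude} can be improved by the martingale argument familiar from
\cite{AW90}.

\begin{lemma}\label{conc}
If $F$ is a deterministic set of at most $n$ edges, then for all $t>0$
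\[
\PP\big(|\log Z_\La(J^F)-\log Z_\La(J)|>t\big)\le 2\exp\big(-c\min\{t^2/n,\,t\}\big).
\]
\end{lemma}

\begin{proof}
Condition on everything except the signs of the couplings in $F$. The difference
$Y=\log Z_\La(J^F)-\log Z_\La(J)$ is an odd function of these signs, so it has mean zero. It changes by at
most $4\beta|J_e|$ when the sign of $J_e$ is changed. The bounded differences inequality and
\eqref{law} give
\[
\E e^{\lambda Y}\le\E\exp\Big(2\lambda^2\beta^2\sum_{e\in F} J_e^2\Big)\le e^{C\lambda^2n}
\qquad\text{for }|\lambda|\le c .
\]
Chernoff's bound concludes the proof.
\end{proof}

\subsection{The Kac--Ward Green function}

Consider a finite graph with vertex set $V$, drawn in the plane with non crossing straight edges, and
weights $x_e\in[-1,1]$. Let
\[
\cZ(x)=2^{-|V|}\sum_{\sigma\in\{-1,1\}^V}\prod_e(1+x_e\sigma_e).
\]
In all our applications $\cZ(x)>0$, and $\av{\cdot}_x$ denotes the associated average.

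We write $\vec e$ for an orientation of $e$, and $-\vec e$ for the opposite one. If the head of
$\vec e$ is the tail of $\vec f$ and $\vec f\ne-\vec e$, let $R(\vec e,\vec f)=e^{i\theta/2}$, where
$\theta\in(-\pi,\pi)$ is the turning angle from $\vec e$ to $\vec f$. Otherwise let $R(\vec e,\vec f)=0$.
Let $X$ be the diagonal matrix with entry $x_e$ at both orientations of $e$. The {\bf Green function} is
\[
G_x=(I-RX)^{-1}R=R+RXR+RXRXR+\cdots .
\]
The series is a sum over non backtracking walks. It converges for small weights, and the identities
derived from it extend to all weights by rationality.

We use two published results. Both are identities between rational functions, so they hold for
weights of either sign.
\begin{itemize}
\item[(K1)] The Kac--Ward formula \cite{KW52,KLM13}: $\det(I-RX)=\cZ(x)^2$.
\item[(K2)] The formula for the inverse \cite{L14,CCK17}. Let $e\neq f$, let $u$ be the head of $\vec e$
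and let $v$ be the tail of $\vec f$. Then
\[
G_x(\vec e,\vec f)=\frac1{\cZ(x)}\sum_\omega e^{i\alpha(\omega)/2}\prod_{g\in\omega}x_g .
\]
The sum runs over the sets $\omega$ of edges other than $e,f$ whose set of vertices of odd degree is
$\{u\}\triangle\{v\}$. Here $\alpha(\omega)$ is the total turning of the path from $\vec e$ to $\vec f$ obtained
by splitting $\omega$ into this path and closed curves, all without crossings.
\end{itemize}

For an Ising model in a box $\La$ we apply this to $\hat\La$. We take $x_e=1$ on the ring and
$x_e=\tanh\beta J_e$ on the inner edges. On a spoke whose outer spin is $\tau_e$ we take
$x_e=\tanh(\beta J_e\tau_e)$, or $x_e=0$ for free boundary conditions. The ring forces its spins to be equal. Hence
$\cZ(x)$ equals $Z^\tau_\La(J)$, or $Z_\La(J)$, up to a positive factor independent of all signs. Also,
$\av{\sigma_u\sigma_v}_x=\av{\sigma_u}^\tau_\La$ when $u\in\La$ and $v$ is on the ring.
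We denote the two Green functions by $G^\tau_\La$ and $G_\La$. From now on their arguments are always
inner edges or spokes, for which $(1-|x_e|)^{-1}\le e^{2\beta|J_e|}$.

The definition of $G_x$ gives the resolvent identity
\begin{equation}\label{res}
G_x-G_{x'}=G_{x'}(X-X')G_x=G_x(X-X')G_{x'} ,
\end{equation}
and reversal of walks gives
\begin{equation}\label{sym}
G_x(-\vec f,-\vec e)=\overline{G_x(\vec e,\vec f)} .
\end{equation}
A walk from $\vec e$ to $-\vec e$ has a purely imaginary phase, and a walk from $\vec e$ to $\vec e$ has a real one.
Using \eqref{sym} and differentiating (K1), we get
\begin{equation}\label{diag}
G_x(\vec e,-\vec e)=0,\qquad
G_x(\vec e,\vec e)=-\partial_{x_e}\log\cZ(x)=\frac{x_e-\av{\sigma_e}_x}{1-x_e^2}.
\end{equation}
In particular $|G_x(\vec e,\pm\vec e)|\le e^{2\beta|J_e|}$. Let $x^F$ denote the weights with the signs in $F$
reversed. Since $\cZ$ is affine in $x_e$,
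\begin{equation}\label{flip}
\cZ(x^{\{e\}})/\cZ(x)=1+2x_eG_x(\vec e,\vec e).
\end{equation}

The other entries are the order--disorder correlations of Kadanoff and Ceva \cite{KC71}. We only need their modulus.

\begin{lemma}\label{KC}
Let $e\ne f$, and let $\gamma$ be a string from a face adjacent to $e$ to a face adjacent to $f$. Put
\[
K=\frac{\cZ(x^\gamma)}{\cZ(x)}\ \max_{u\in e,\,v\in f}|\av{\sigma_u\sigma_v}_{x^\gamma}| .
\]
Then, for all orientations,
\[
|G_x(\vec e,\vec f)|\le e^{2\beta(|J_e|+|J_f|)}K,
\qquad
K\le\sum_{\pm,\pm}|G_x(\pm\vec e,\pm\vec f)| .
\]
\end{lemma}

\begin{proof}
Close the path in (K2) by a fixed curve running along $\gamma$. By Whitney's formula, a closed curve with
$n$ self crossings and total turning $\alpha$ has $e^{i\alpha/2}=-(-1)^n$. The closed curves of $\omega$ do not
cross the path, so each of them crosses the added curve an even number of times. Hence
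$e^{i\alpha(\omega)/2}$ equals $(-1)^{|\omega\cap\gamma|}$ times a phase independent of $\omega$. It follows that
\[
\cZ(x)\,|G_x(\vec e,\vec f)|=|N_{uv}|,\qquad
N_{uv}=2^{-|V|}\sum_\sigma\sigma_u\sigma_v\prod_{g\ne e,f}(1+x^\gamma_g\sigma_g).
\]
Multiplying by $\sigma_e$ moves $u$ to the other endpoint of $e$, and similarly for $f$. The first inequality
follows by inserting $1=(1+x_g^\gamma\sigma_g)(1-x_g^\gamma\sigma_g)/(1-x_g^2)$ for $g=e,f$ in $N_{uv}$. The second follows by
expanding the factors of $e$ and $f$ in $\cZ(x^\gamma)\av{\sigma_u\sigma_v}_{x^\gamma}$.
\end{proof}

\subsection{Tame boxes and good boxes}

Let $B\subset\La_{L-1}$ be a box, and let $G$ be either $G^\tau_{\La_L}$ or $G_{\La_L}$. Apply \eqref{res} with $x'$ equal to
$x$ on the inner edges of $B$ and to zero elsewhere. If the head of $\vec e$ is in $B$, we obtain
\begin{equation}\label{box}
G(\vec e,\vec f)=G_B(\vec e,\vec f)+\sum_{\vec y}G_B(\vec e,\vec y)\,x_y\,G(\vec y,\vec f).
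\end{equation}
Here $\vec y$ runs over the spokes of $B$, oriented outwards. The first term on the right is understood to be zero unless
the tail of $\vec f$ is in $B$.

\begin{defi}
A box $B=\La_r(v)$ is {\bf tame} if $|G_B(\vec e,\vec f)|\le \exp(r^{3/5})$ for all $\vec e,\vec f$. It is
{\bf $m$-good} if
\[
\sum_{\vec y}|G_B(\vec e,\vec y)|\le e^{-mr}
\]
for each of the four edges $\vec e$ with head $v$, the sum being over the outward spokes of $B$.
\end{defi}

Goodness depends only on the couplings of the inner edges of $B$. Tameness is likely at every
temperature.

\begin{lemma}\label{tame}
For $r\ge C$, a box of radius $r$ is tame with probability at least $1-\exp(-r^{1/6})$.
\end{lemma}

\begin{proof}
For each of the $O(r^4)$ pairs $e\ne f$ choose a string of at most $4r+2$ edges, and apply Lemma~\ref{conc}
with $t=r^{3/5}/2$. Require also that $4\beta|J_e|\le r^{3/5}/2$ for all edges of the box. These conditions fail with
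total probability at most $Cr^4\exp(-cr^{1/5})$. When they hold, Lemma~\ref{KC} and \eqref{diag} show that the box is tame.
\end{proof}

\section{Main results}

\subsection{A finite volume criterion for uniqueness}

We compare three functions of the couplings. The first is the free two point function,
\[
\Theta_L=\max\big\{|\av{\sigma_u\sigma_z}_{\La_L}|:\ u\in\La_1,\ z\in\partial\La_L\big\}.
\]
The second is a truncated correlation, which could be small even in the presence of long range order. With
$\Pi_L$ the set of spokes of $\La_{\lfloor L/2\rfloor}$, it is
\[
\Xi_L=\max\big\{|\av{\sigma_u\sigma_z\sigma_e}_{\La_L}-\av{\sigma_u\sigma_z}_{\La_L}\av{\sigma_e}_{\La_L}|:\
u\in\La_1,\ z\in\partial\La_L,\ e\in\Pi_L\big\}.
\]
The third is the influence of the worst boundary condition for the given couplings,
\[
\Delta_L=\max_\tau\Big(|\av{\sigma_0}^\tau_{\La_L}|+\max_{e\ni0}|\av{\sigma_e}^\tau_{\La_L}-\av{\sigma_e}_{\La_L}|\Big).
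\]

\begin{theorem}\label{main}
Assume \eqref{law}. For each $\beta_1<\infty$ there is $L_0$ such that, for every $0<\beta\le\beta_1$, the following
conditions are equivalent.
\begin{itemize}
\item[(a)] For some $L\ge L_0$, $\ \PP\big(\Theta_L\ge \exp(-L^{3/4})\big)<L^{-20}$.
\item[(b)] For some $L\ge L_0$, $\ \PP\big(\Xi_L\ge \exp(-2L^{3/4})\big)<L^{-22}$.
\item[(c)] There is $c>0$ such that $\Delta_L\le e^{-cL}$ with overwhelming probability as $L\to\infty$.
\end{itemize}
When they hold, the EA model on $\Z^2$ has exactly one Gibbs state at inverse temperature $\beta$, for almost every $J$.
The set of $\beta>0$ at which (c) holds is open.
\end{theorem}

\begin{remark}
In (c) the maximum over $\tau$ is taken after the couplings are chosen, while (a) and (b) involve no
boundary condition at all. The exponents $3/4$ and $3/5$ are chosen for convenience. What the proof uses is that
both exceed the exponent $1/2$ of the fluctuations in Lemma~\ref{conc}.
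\end{remark}

The main implication is from (a) to (c). It is prepared in the next two subsections.

\subsection{From one scale to all scales}

The first step is a multiscale induction of the kind used for Anderson localization \cite{FS83,DK89}.
Lemma~\ref{tame} takes the place of the Wegner estimate.

\begin{proposition}\label{msa}
Suppose that (a) holds for $L=\ell_0$, and let $\ell_{k+1}=\lfloor\ell_k^{3/2}\rfloor$ and $m=\frac14\ell_0^{-1/4}$.
If $L_0$ is large enough, then for all $k\ge0$
\[
\PP(\La_{\ell_k}\text{ is not $m$-good})\le\ell_k^{-18-k}.
\]
\end{proposition}

\begin{proof}
Let $m_0=2m$ and $m_{k+1}=(1-14\ell_k^{-1/2})m_k-2\ell_{k+1}^{-2/5}$. For large $L_0$ all the $m_k$ are at least $m$.
We prove the bound with $m_k$ in place of $m$, by induction.

For $k=0$ there are $16(2L+1)$ pairs $(\vec e,\vec y)$ in the definition of goodness. Choose for each of them a
string $\gamma$ of at most $4L+2$ edges, as in Lemma~\ref{KC}. Since $J^\gamma$ has the law of $J$, with probability at least
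$1-L^{-18}$ all these strings satisfy
\[
\Theta_L(J^\gamma)<\exp(-L^{3/4}),\qquad Z_{\La_L}(J^\gamma)\le \exp(L^{3/5})\,Z_{\La_L}(J),
\]
and $\beta|J_g|\le L^{3/5}$ for all edges $g$ of the box. With free boundary conditions the ring spins are independent of the
others. So Lemma~\ref{KC} bounds each of the entries $G_{\La_L}(\vec e,\vec y)$ by $\exp(5L^{3/5}-L^{3/4})$, and the box is $m_0$-good.

For the inductive step write $\ell=\ell_k$, $L'=\ell_{k+1}$. Call $v\in\La_{L'}$ bad if $\La_\ell(v)$ is not
$m_k$-good. Suppose that
\begin{itemize}
\item any two bad vertices are at distance at most $2\ell$;
\item the box $\La_{L'}$ is tame, and so are all boxes of radius $2\ell$ centered in $\La_{L'}$.
\end{itemize}
Disjoint boxes are independent, so these conditions fail with probability at most
\[
(2L'+1)^4\ell^{-36-2k}+\big((2L'+1)^2+1\big)\exp(-\ell^{1/6})\le (L')^{-19-k}.
\]
Here we used that $\ell_0$ is large and that $k=O(\log\log\ell)$.

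Fix an outward spoke $\vec z$ of $\La_{L'}$. Let $\Phi(v)$ be the maximum of $|G_{\La_{L'}}(\vec e,\vec z)|$ over the
edges $\vec e$ with head $v$. Consider a vertex $v$ with $|v|\le L'-6\ell$.

If $v$ is not bad, then by \eqref{box} there is $v'$ with $|v'-v|=\ell+1$ and $\Phi(v)\le e^{-m_k\ell}\Phi(v')$.
We call this a regular step.

If bad vertices exist, fix one of them, $b$. When $v$ is bad it lies in $\La_{2\ell}(b)$. We apply \eqref{box} to this
tame box, which leads to a vertex at distance $2\ell+1$ from $b$. That vertex is not bad, and we make a regular step from it. Altogether we reach
$v'$ with $|v'-b|\le3\ell+2$ and
\[
\Phi(v)\le4(4\ell+1)\exp\big((2\ell)^{3/5}-m_k\ell\big)\Phi(v')\le\tfrac12\Phi(v'),
\]
since $m_k\ell\ge\ell^{3/4}/4$. All the boxes used lie in $\La_{L'-1}$, so the first term of \eqref{box} vanishes.

Start from the origin and iterate, stopping when $|v|>L'-6\ell$. If the iteration never stops, then $\Phi(0)=0$.
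Otherwise, the regular steps made before the first bad vertex and after the last one cover a distance of at least
$L'-12\ell$. At the final vertex $\Phi\le\exp((L')^{3/5})$, by tameness. Summing over $\vec z$ gives the bound
\[
4(2L'+1)\exp\Big((L')^{3/5}-m_k\frac{\ell}{\ell+1}(L'-12\ell)\Big)\le e^{-m_{k+1}L'} .
\]
Thus $\La_{L'}$ is $m_{k+1}$-good.
\end{proof}

\subsection{Arbitrary boundary conditions}\label{sec:bc}

In this subsection we assume the conclusion of Proposition~\ref{msa}. We write
\[
\La=\La_L,\qquad \mu=m/2,\qquad M=\max\{1,\log\E e^{\beta|J_e|}\}.
\]
We let $\ell$ be the largest of the $\ell_k$ not exceeding $L^{1/2}$, so that $\ell\ge L^{1/3}$.

Given an integer $N$, let $\Gamma$ be the family of the symmetric differences of at most $N$ straight strings of
$\hat\La$. Let $\cE_N$ be the event that the following two properties hold.
\begin{itemize}
\item[(E1)] Every straight string $\gamma$ satisfies $\beta\sum_{e\in\gamma}|J_e|\le M|\gamma|+L^{3/5}$.
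\item[(E2)] For every $\gamma\in\Gamma$,
\[
|\log Z_\La(J^\gamma)-\log Z_\La(J)|\le L^{3/5}.
\]
Moreover, for the couplings $J^\gamma$, the box $\La$ is tame and all boxes of radius $\ell$ contained in $\La$ are $m$-good.
\end{itemize}
The size of $\Gamma$ is polynomial in $L$, and each $J^\gamma$ has the law of $J$. Chernoff's bound,
Lemmas~\ref{conc} and \ref{tame}, and Proposition~\ref{msa} therefore show that $\cE_N$ has overwhelming probability
for each fixed $N$. This event does not refer to boundary conditions, and {\em the rest of the subsection is deterministic}.
We take $L$ large, depending on $\beta$, $m$ and $N$. Note that (E1) gives $\beta|J_e|\le 2L^{3/5}$ for each edge.

The {\bf depth} of an inner edge or spoke $e$ is $h(e)=L-\max_{v\in e}|v|$. We call $e$ {\bf shallow} if $h(e)\le\ell$.
The next lemma says that if no arc reversal gains more than $a$, then the boundary is not felt much beyond depth $a/\mu$.

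\begin{lemma}\label{screen}
Suppose that $\cE_N$ occurs. Let $\tau$ and $a\ge0$ be such that $Z_\La^{\tau^I}(J)\le e^aZ_\La^\tau(J)$ for all
arcs $I$. Then the following hold.
\begin{itemize}
\item[(i)] For all $e,f$,
\[
|G^\tau_\La(\vec e,\vec f)-G_\La(\vec e,\vec f)|\le \exp\big(a+CL^{3/5}-\mu h(e)-\mu h(f)\big).
\]
If $f$ is shallow, then also $|G^\tau_\La(\vec e,\vec f)|\le \exp\big(a+CL^{3/5}-\mu h(e)\big)$.
\item[(ii)] Let $w=\lceil(a+L^{2/3})/\mu\rceil$. If $\gamma$ is the symmetric difference of at most $N$ straight
strings made of edges of depth at least $w$, then
\[
|\log Z^\tau_\La(J^\gamma)-\log Z^\tau_\La(J)|\le2L^{3/5}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
{\em Step 1: a maximum principle.} Take the couplings to be $J^\gamma$ for some $\gamma\in\Gamma$. Let
$D=G^\tau_\La-G_\La$, and let $S$ be the maximum of $|G^\tau_\La(\vec e,\vec f)|$ over pairs of shallow edges. We claim that
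\begin{align}
|D(\vec e,\vec f)|&\le(S+1)\exp\big(CL^{3/5}-\mu h(e)-\mu h(f)\big),\label{mp1}\\
|G^\tau_\La(\vec e,\vec f)|&\le(S+1)\exp\big(CL^{3/5}-\mu h(e)\big)\qquad\text{for shallow }f.\label{mp2}
\end{align}

If $e$ is not shallow, the box of radius $\ell$ around the head of $\vec e$ lies in $\La_{L-1}$. Write \eqref{box} for
both Green functions and subtract. The first terms cancel, so goodness gives
\[
|D(\vec e,\vec f)|\le e^{-m\ell}|D(\vec y,\vec f)|
\]
for some $\vec y$ with $h(y)\ge h(e)-\ell-1$. Iterating until a shallow edge is reached,
\[
|D(\vec e,\vec f)|\le e^{-\mu(h(e)-\ell)}\max_{y\text{ shallow}}|D(\vec y,\vec f)| .
\]
By \eqref{sym} the same holds in the second variable. On shallow pairs $|D|\le S+\exp(L^{3/5})$, by tameness, and
\eqref{mp1} follows.

If $f$ is shallow and $h(e)>2\ell+1$, the first term of \eqref{box} vanishes. The same
iteration then applies to $G_\La$ itself and gives
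\[
|G_\La(\vec e,\vec f)|\le \exp\big(L^{3/5}-\mu(h(e)-2\ell-1)\big).
\]
Together with \eqref{mp1}, this proves \eqref{mp2}.

\smallskip
{\em Step 2: proof of (i).} Two shallow edges can be joined by a string consisting of an arc $I$ and two straight
strings of at most $\ell+1$ edges each. For the couplings $J$, we combine Lemma~\ref{KC}, \eqref{crude}, (E1) and the hypothesis on
$\tau$, using \eqref{diag} when the two edges coincide. This gives
\[
S\le S_*:=\exp(a+CL^{3/5}).
\]
Now (i) follows from Step 1.

\smallskip
{\em Step 3: proof of (ii).} Reverse the couplings one edge at a time, along one straight string after the other. There are
at most $N(2L+1)$ reversals, and every intermediate set belongs to $\Gamma$. We show by induction that $S\le 2S_*$ at every stage.

Let $g$ be the next edge, and let $G$ and $G'$ be the Green function with boundary condition $\tau$ before and after its
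reversal. The change $W$ in the matrix $X$ is supported on the two orientations of $g$, and its entries have modulus at most $2$.
Using \eqref{res} twice,
\[
G'=G+GWG+GWG'WG .
\]
By \eqref{mp2} and \eqref{sym}, the entries of $G$ between $g$ and a shallow edge are at most
$\exp(CL^{3/5}-L^{2/3})$. By \eqref{diag}, the entries of $G'$ between $g$ and $g$ are at most $\exp(4L^{3/5})$. So each reversal
increases $S$ by at most $\exp(-L^{2/3})$, and the bound $S\le2S_*$ persists.

By \eqref{flip}, the reversal of $g$ multiplies $Z^\tau_\La$ and $Z_\La$ by two factors that differ by
$2|x_gD(\vec g,\vec g)|$. This is at most $\exp(-L^{2/3})$, by \eqref{mp1}. By \eqref{crude}, both factors are at least
$\exp(-4L^{3/5})$. Taking logarithms and summing over the reversals, we find
\[
\Big|\log\frac{Z^\tau_\La(J^\gamma)}{Z^\tau_\La(J)}-\log\frac{Z_\La(J^\gamma)}{Z_\La(J)}\Big|\le1 .
\]
Now (ii) follows from (E2).
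\end{proof}

The only obvious bound on $a$ is $CL$, and then $w$ may exceed the size of the box. The next proposition
overcomes this difficulty.

\begin{proposition}\label{arcs}
For every $\delta>0$ there is $N$ such that, for large $L$, the event $\cE_N$ implies
\[
Z^{\tau^I}_\La(J)\le e^{\delta L}Z^\tau_\La(J)\qquad\text{for all boundary conditions $\tau$ and all arcs $I$.}
\]
\end{proposition}

\begin{proof}
Choose $\eta>0$ with $\eta<\mu/4$ and $(8M/\mu+1)\eta<\delta$. Then choose $K\ge1$ with
\[
\eta\sum_{k=0}^K\frac1{k+1}>20M,
\]
and let $N=2K$.

Fix $\tau$. Let $Z_k$ be the maximum of $Z^{\tau'}_\La(J)$ over all $\tau'$ obtained from $\tau$ by reversing at most
$k$ arcs in succession, and put $a_k=\log(Z_{k+1}/Z_k)\ge0$. We have to show that $a_0\le\delta L$.

The spokes form four straight strings. By \eqref{crude} and (E1),
\[
\sum_{k=0}^Ka_k=\log\frac{Z_{K+1}}{Z_0}\le8\big(M(2L+1)+L^{3/5}\big)\le20ML .
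\]
By the choice of $K$ there is therefore some $k\le K$ with
\begin{equation}\label{pigeon}
a_k\le\frac{\eta L}{k+1}.
\end{equation}
Let $\tau'$ attain $Z_k$. Reversing one more arc gives a partition function at most $Z_{k+1}$. So $\tau'$ satisfies the hypothesis
of Lemma~\ref{screen} with $a=a_k$. The corresponding depth $w$ is less than $L/2$, and \eqref{pigeon} gives
\[
kw\le\eta L/\mu+o(L).
\]
Here and below, $o(L)$ is uniform in $\tau$.

We now return from $\tau'$ to $\tau$, by reversing the same arcs. By \eqref{gauge}, each arc can be replaced
by any string with the same end faces. From each end face we go to the square of faces of norm at most $L-w-\frac12$, along a
leg made of two straight strings of at most $w+1$ edges each. Inside that square we join the two legs by two straight strings, whose
edges have depth at least $w$.

There are at most $2k\le N$ deep strings. By Lemma~\ref{screen}(ii), reversing all of them changes
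$\log Z_\La^{\tau'}$ by at most $2L^{3/5}$. There are at most $2k$ legs, and by \eqref{crude} and (E1) each costs at most
$4(M(w+1)+L^{3/5})$. Hence
\[
\log\frac{Z_k}{Z_0}\le2L^{3/5}+8k\big(M(w+1)+L^{3/5}\big)\le\frac{8M\eta}{\mu}L+o(L).
\]
Finally,
\[
a_0\le\log\frac{Z_{k+1}}{Z_0}=a_k+\log\frac{Z_k}{Z_0}\le\Big(\frac{8M}\mu+1\Big)\eta L+o(L)\le\delta L . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

{\em (a) implies (c).} We keep the notation of Section~\ref{sec:bc}. Choose $\delta>0$ with $(2M/\mu+1)\delta\le\mu/4$, and take
$N$ from Proposition~\ref{arcs}. Let $\gamma_0$ be the straight string from the face $(\frac12,\frac12)$ to the boundary face
$(L+\frac12,\frac12)$. With overwhelming probability, $\cE_N$ occurs both for $J$ and for $J^{\gamma_0}$. Lemma~\ref{screen}
then applies to both sets of couplings, with $a=\delta L$, for every $\tau$.

For an edge $e$ containing the origin, \eqref{diag} and Lemma~\ref{screen}(i) give
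\[
|\av{\sigma_e}^\tau_\La-\av{\sigma_e}_\La|\le|G^\tau_\La(\vec e,\vec e)-G_\La(\vec e,\vec e)|
\le\exp\big((\delta-2\mu)L+o(L)\big).
\]

For the magnetization let $e=\{(0,0),(1,0)\}$, and let $f$ be the spoke $\{(L,0),(L+1,0)\}$. Apply the second inequality of
Lemma~\ref{KC} to the couplings $J^{\gamma_0}$, with the string $\gamma_0$, which turns them back into $J$. Lemma~\ref{screen}(i)
for $J^{\gamma_0}$ bounds the four Green function entries, and we get
\[
|\av{\sigma_0}^\tau_\La|\le\frac{Z^\tau_\La(J^{\gamma_0})}{Z^\tau_\La(J)}\,\exp\big((\delta-\mu)L+o(L)\big).
\]
To bound the ratio, split $\gamma_0$ into its edges of depth at least $w$ and its last $w$ edges. Lemma~\ref{screen}(ii) for $J$
handles the first part, and \eqref{crude} with (E1) the second. So the ratio is at most $\exp(2M\delta L/\mu+o(L))$.
Altogether, $\Delta_L\le e^{-\mu L/2}$ for large $L$.

\smallskip
{\em (c) implies (b).} Condition on the spins outside the box $B=\La_{\lfloor L/4\rfloor}(u)$. This shows that
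$|\av{\sigma_u\sigma_z}_{\La_L}|$ and $|\av{\sigma_u\sigma_z\sigma_e}_{\La_L}|$ are both at most
$\max_\tau|\av{\sigma_u}^\tau_B|$. By translation invariance, (c) gives $\Theta_L,\Xi_L\le e^{-c'L}$ with overwhelming
probability, for some $c'>0$. In particular the inequalities in (a) and (b) hold for all large $L$.

\smallskip
{\em (b) implies (a).} Reverse the couplings in $\Pi_L$ one at a time. Reversing $J_e$ multiplies the Gibbs weights by
$e^{-2\beta J_e\sigma_e}$. It therefore changes the average of an observable $A$ by at most $e^{4\beta|J_e|}$ times the modulus of the
covariance of $A$ and $\sigma_e$.

Reversing all of $\Pi_L$ amounts to reversing the spins in $\La_{\lfloor L/2\rfloor}$, and this changes the sign of
$\av{\sigma_u\sigma_z}_{\La_L}$. Hence
\[
2\Theta_L(J)\le\sum_{e\in\Pi_L}e^{4\beta|J_e|}\,\Xi_L(J^{F_e}),
\]
where $F_e$ is the set of edges reversed before $e$. Each $J^{F_e}$ has the law of $J$, and $|\Pi_L|\le4(L+1)$. So, with probability
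greater than $1-L^{-20}$, all the $\Xi_L(J^{F_e})$ are less than $\exp(-2L^{3/4})$ and $\beta|J_e|\le L^{3/5}$ on $\Pi_L$.
This gives (a), if $L_0$ is large enough.

\smallskip
{\em Uniqueness.} Assume (c). By the Borel--Cantelli lemma, translation invariance and the DLR equations, almost every $J$ has the following
property:
\begin{itemize}
\item[(U)] every Gibbs state $\nu$ has $\nu(\sigma_v)=0$ for all $v$, and for each edge $e$ the value $\nu(\sigma_e)$ does not depend on $\nu$.
\end{itemize}
Almost surely, (U) holds simultaneously for all $J^F$ with $F$ finite. Let
\[
W_F=\exp\Big(-2\beta\sum_{e\in F}J_e\sigma_e\Big).
\]
If $\nu$ is a Gibbs state for $J$, then $\nu^F=W_F\,\nu/\nu(W_F)$ is a Gibbs state for $J^F$. For $e\notin F$ we have
$\nu(W_{F\cup\{e\}})=\nu(W_F)\,\nu^F(e^{-2\beta J_e\sigma_e})$. By (U) and induction on $F$, the value $\nu(W_F)$ does not depend on $\nu$, and
$\nu(\sigma_vW_F)=0$. Since no coupling vanishes, the functions $W_F$ and $\sigma_vW_F$ span all local functions. So $\nu$ is
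unique.

\smallskip
{\em Openness.} Suppose that (c) holds at $\beta$, and take $\beta_1=\beta+1$. Then (a) holds for some $L\ge L_0$. Since $\Theta_L$ is
continuous in $\beta$, the probability in (a) is upper semicontinuous in $\beta$. So (a) holds with the same $L$ at all nearby inverse
temperatures, and hence so does (c). \qed

\section{Applications and related works}

In this section $L_0$ is as in Theorem~\ref{main}, enlarged if necessary.

\subsection{Weak and strong uniqueness}

\begin{corollary}\label{weak}
Suppose that for one $L\ge L_0$
\begin{equation}\label{mean}
\E\,\av{\sigma_u\sigma_z}_{\La_L}^2\le\exp(-3L^{3/4})\qquad\text{for all }u\in\La_1,\ z\in\partial\La_L .
\end{equation}
Then, for almost every $J$, there is a unique Gibbs state $\nu$, and $|\nu(\sigma_0\sigma_v)|\le C(J)e^{-c|v|}$ for all $v$,
with a deterministic $c>0$. In particular, this holds whenever the left side of \eqref{mean} decays exponentially in $L$.
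\end{corollary}

\begin{proof}
Markov's inequality and a union bound over $u$ and $z$ give (a). The decay follows from (c), the Borel--Cantelli lemma, and
the bound $|\nu(\sigma_0\sigma_v)|\le\Delta_{|v|-1}$.
\end{proof}

Thus exotic states like those of \cite{GNS93} cannot occur in the planar model at a temperature at which the
correlation length is finite.

The corollary does not follow from general facts about two dimensional systems. The planar Potts model with $q>4$ states has,
at its transition point, exponential decay under free boundary conditions and several Gibbs states \cite{DGHMT21}. The theorem of
Martinelli, Olivieri and Schonmann \cite{MOS94}, which shows that weak mixing implies strong mixing in the plane, starts from a
bound that is already uniform in the boundary condition. The same is true of the finite volume conditions of Dobrushin and
Shlosman \cite{DS85}.

The closest analogue of Theorem~\ref{main} is the finite volume criterion that follows from Simon's
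inequality \cite{S80} for ferromagnets. That criterion rests on correlation inequalities which fail in the presence of frustration.
The view of the random bond Ising model as a localization problem for fermions comes from the physics literature
\cite{CF97,RL01,MC02}.

\subsection{Blue bonds}

Take two independent copies $\sigma,\sigma'$ of the model in $\La_L$, with the same couplings and free boundary conditions.
Following \cite{MNS08}, declare each edge that is satisfied in both copies to be blue with probability $1-e^{-4\beta|J_e|}$,
independently of the other edges.

\begin{corollary}
Suppose that for one $L\ge L_0$ the probability that a blue path joins $\La_1$ to $\partial\La_L$, averaged over the
couplings, is at most $\exp(-2L^{3/4})$. Then the Gibbs state is almost surely unique, and (c) holds.
\end{corollary}

\begin{proof}
In the joint distribution of spins and blue bonds, an edge that is not blue has weight $e^{-2\beta|J_e|}$ if $\sigma_e=\sigma'_e$,
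and weight $1$ otherwise. The distribution is therefore invariant under reversing both copies on a blue cluster. So $\Theta_L$ is at
most the probability of a blue path from $\La_1$ to $\partial\La_L$ for the given couplings. Markov's inequality gives (a).
\end{proof}

The criterion of \cite{G18} needs no rate of decay, but it must be checked in infinite volume and for all boundary conditions.
Here a rate is needed, but only in one free box. We do not know whether (c) implies the absence of blue percolation in the plane.
Recent results on blue clusters and related representations are in \cite{P26a,P26b,GNS26}.

\subsection{The zero temperature conjecture}

\begin{corollary}
Suppose that, with positive probability, there is more than one Gibbs state at inverse temperature $\beta$. Then for every
$L\ge L_0$
\[
\E\,\Theta_L^2\ge\exp(-3L^{3/4})\qquad\text{and}\qquad\E\,\Xi_L^2\ge\exp(-5L^{3/4}).
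\]
\end{corollary}

\begin{proof}
Otherwise Markov's inequality gives (a) or (b).
\end{proof}

So a phase with several Gibbs states cannot have a finite correlation length, even for truncated correlations. This is
in contrast with the ferromagnet, and it agrees with the prediction of Fisher and Huse \cite{FH88} that an ordered spin glass is
massless. The reversal of a separating set of edges, which we used to pass from (b) to (a), is a positive temperature form of the
gauge argument applied to ground states in \cite{C23}.

By Theorem~\ref{main}, the statement that the planar EA model has a unique Gibbs state with exponentially small boundary influence at
all positive temperatures is equivalent to the following one: for every $\beta$ there is a box of radius at least $L_0$ in which (a) holds.
For $\pm J$ couplings and given $\beta$ and $L$, condition (a) concerns finitely many finite sums. What remains open is to produce such
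a box for every $\beta$, that is, to exclude a massless phase.

\end{document}
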